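\documentclass[10pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{Def}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imm}{Im}

\title[Non-Hermitian random matrices on graphs of bounded degree]{Non-Hermitian random matrices on graphs of bounded degree: Determinant approximation and limiting ESDs}
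\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider any sequence of finite Schreier graphs converging locally to a Cayley graph, and put independent weights with H\"older continuous laws on the directed edges. We prove that the empirical spectral distribution of the weighted adjacency matrix converges almost surely to the Brown measure of the limiting operator, and that its normalized determinant converges to the Fuglede--Kadison determinant. The graphs are deterministic and have bounded degree, and neither amenability nor expansion is assumed. On Cayley graphs of finite quotients, and on expanders, a random diagonal is enough. In particular, the oriented Kesten--McKay law holds for every locally tree-like regular digraph carrying arbitrarily small random phases, and determinant approximation holds for every residually finite group under arbitrarily weak diagonal disorder. The proof trades the singularity of the logarithm for a diagonal scaling of the matrix, which is then bounded by means of a trace identity.
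\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We write $\mu_M=n^{-1}\sum_i\delta_{\lambda_i}$ for the \emph{empirical spectral distribution} (ESD) of a matrix $M\in\C^{n\times n}$, with eigenvalues repeated according to algebraic multiplicity. When $M$ is Hermitian and has a bounded number of entries in each row, $\mu_M$ is governed by the local structure of the underlying graph. The model result is due to McKay \cite{McKay}.

\begin{theo}[Kesten--McKay law]
Let $G_n$ be $d$-regular graphs on $n$ vertices having $o(n)$ cycles of each fixed length. Then the ESDs of their adjacency matrices converge to the spectral measure of the $d$-regular tree.
\end{theo}

The proof counts closed walks. It applies to every locally convergent sequence of graphs of bounded degree, with or without random Hermitian weights.

For directed graphs, counting walks does not identify the ESD. The directed cycle and the directed path have the same local limit, yet the eigenvalues of the first fill the unit circle and those of the second vanish. The natural candidate for the limit is the Brown measure of the limiting operator, and this is what the cavity method computes on tree-like graphs \cite{RPC,MNR}. For instance, the regular directed tree gives the oriented Kesten--McKay law, conjectured for random regular digraphs in \cite{BC}. To justify such a prediction one has to show that
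\begin{equation}\label{problem}
\frac1n\log|\det(X_n-z)|\longrightarrow\log\Delta(x-z),
\end{equation}
where $x$ is the local limit of $X_n$ and $\Delta$ is the Fuglede--Kadison determinant. The inequality $\limsup\le$ always holds. The reverse inequality can be destroyed by a few very small singular values.

The same problem is central in the theory of $L^2$-invariants, where $X_n$ is the image of an element of a group ring in a finite quotient and \eqref{problem} is known as \emph{determinant approximation} \cite{Luck,Lucksurvey}. For complex coefficients it already fails on the group $\Z$: take the shift minus a point of the unit circle that is extremely close to roots of unity. A vanishing full Gaussian perturbation restores convergence to the Brown measure \cite{Sniady}, but it replaces the graph by a complete one.

Most known cases of \eqref{problem} for random matrices need a degree that tends to infinity. Beyond the circular law \cite{TV}, Cook, Hachem, Najim and Renfrew \cite{CHNR} treated dense matrices with a variance profile, Rudelson and Tikhomirov \cite{RT} treated sparse i.i.d.\ matrices, and Cook \cite{Cook} treated dense random regular digraphs with random weights. Recently Han \cite{Han} reached periodic band matrices of any growing bandwidth. Han and Song \cite{HanSong} reached all doubly stochastic profiles whose largest variance tends to zero, under a continuity condition on the entries. In bounded degree, Goldsheid and Khoruzhenko \cite{GK} solved the one-dimensional Hatano--Nelson model \cite{HN} with transfer matrices, and Sah, Sahasrabudhe and Sawhney \cite{SSS} proved convergence for the Erd\H os--R\'enyi digraph by exploiting the randomness of the graph. We know of no earlier result for arbitrary deterministic graphs of bounded degree with a given non-amenable limit, even when the limit is a tree and the weights are Gaussian.

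In this article we prove \eqref{problem} for all sofic approximations of all groups, with independent continuously distributed weights. Our argument has a parallel in the way \cite{CHNR} controls the logarithm. There, a pair of positive vectors solves regularized \emph{Master Equations}, and is bounded by playing an upper bound on products of its components against a trace identity, with the help of the graph of the matrix. In bounded degree no such closed system is available. We show that a pair of scaling vectors, obeying an analogous product bound and trace identity, can take its place.

\subsection{The model}
Let $\Gamma$ be a countable group with identity $1$. A \emph{sofic approximation} of $\Gamma$ consists, for each $n$ in an infinite set of integers, of permutations $(\sigma_g)_{g\in\Gamma}$ of $[n]$ with $\sigma_1=\mathrm{id}$, subject to two conditions. For fixed $g,h$ we have $\sigma_g\sigma_h(i)=\sigma_{gh}(i)$ for all but $o(n)$ points $i$. For fixed $g\ne1$, the permutation $\sigma_g$ has $o(n)$ fixed points.

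\begin{Def}[Weighted Schreier matrix]\label{def:model}
Fix a sofic approximation of $\Gamma$, a finite set $S\subset\Gamma$ containing $1$, and probability measures $(\nu_s)_{s\in S}$ on $\C$. An \emph{edge} is a pair $e=(i,s)\in[n]\times S$. Its row is $i$, its column is $\sigma_s(i)$ and its label is $s$. Let the weights $\xi_{(i,s)}$ be independent with laws $\nu_s$, and set
\[
X_n=\sum_e\xi_eE_e,
\]
where $E_e$ is the matrix unit in the row and column of $e$.
\end{Def}

\subsection{The limiting operator}
Let $x$ be the random operator on $\ell^2(\Gamma)$ whose $(g,sg)$ entries are independent with laws $\nu_s$, the other entries being zero. It is affiliated with the crossed product of the Bernoulli shift by $\Gamma$, whose trace is $\tau(a)=\E\,a_{1,1}$. Under our assumptions $\tau(\log^+|x|)<\infty$. Put
\[
\log\Delta(x-z)=\lim_{t\downarrow0}\tfrac12\tau\log\big(t^2+|x-z|^2\big).
\]
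This function of $z$ is subharmonic, and its Laplacian divided by $2\pi$ is a probability measure $\mu_x$, the \emph{Brown measure} of $x$ \cite{Brown,HS}.

\section{Presentation of the results}

\subsection{Notational preliminaries}
For $u\in\R^n$ we write $e^u=\diag(e^{u_i})$ and $u(I)=\sum_{i\in I}u_i$. The submatrix of $Y$ with rows $I$ and columns $J$ is $Y_{I,J}$, and the empty determinant equals $1$. By the Cauchy--Binet formula,
\begin{equation}\label{ell}
\ell(Y):=\tfrac12\log\det(1+Y^*Y)=\tfrac12\log\sum_{|I|=|J|}|\det Y_{I,J}|^2 .
\end{equation}
A \emph{scaling} is a pair $(u,v)\in\R^n\times\R^n$. Given an $n\times n$ matrix $X$, we attach to it the numbers $T=\sum_iu_i+\sum_jv_j$ and
\begin{equation}\label{F}
F(u,v)=\ell(e^uXe^v)-T=\tfrac12\log\sum_{|I|=|J|}|\det X_{I^c,J^c}|^2\,e^{-2u(I)-2v(J)} .
\end{equation}
The function $F$ is convex, nonincreasing in each coordinate, and at least $\log|\det X|$. If $u$ and $v$ are constant vectors with $u_i+v_j=c$, then $F=\frac12\log\det(e^{-2c}+X^*X)$.

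The letter $C$ denotes constants that depend only on the data in the assumptions and on $z$.

\subsection{Model assumptions}
We call the law of $\xi$ \emph{regular} if, for some $\gamma\in(0,1]$ and $C_0<\infty$,
\begin{equation}\label{regular}
\E|\xi|^\gamma\le C_0,\qquad \sup_{\zeta\in\C}\E|\xi-\zeta|^{-\gamma}\le C_0 .
\end{equation}
This holds when $\xi$ has a moment of some positive order and a bounded density on the plane, on a line or on a circle.

\begin{itemize}
\item[{\bf A0}] (Weights). Each $\nu_s$ is regular or is a point mass, and at least one is regular.
\end{itemize}
The main result uses in addition one of the next two assumptions.
\begin{itemize}
\item[{\bf A1}] (Random edges). The law $\nu_s$ is regular for every $s\neq1$.
\item[{\bf A2}] (Finite quotients). The set $[n]$ is a quotient $\Gamma/\Gamma_n$ by a normal subgroup, $\sigma_g$ is left multiplication by $g$, and each $g\ne1$ lies in only finitely many $\Gamma_n$.
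\end{itemize}
Our last assumption concerns deterministic matrices $M_n$ with no group structure. It is a bounded-degree counterpart of the robust irreducibility of \cite{CHNR}.
\begin{itemize}
\item[{\bf A3}] (Expansion). There are constants $k,\sigma_0,\kappa>0$ with the following properties. Each row and column of $M_n$ has at most $k$ nonzero entries, all of modulus at most $k$. For each $I\subset[n]$, at least $\kappa\min(|I|,|I^c|)$ pairs $(i,j)\in I\times I^c$ satisfy $|(M_n)_{ij}|\ge\sigma_0$.
\end{itemize}

\subsection{Statement of the results}

\begin{theo}[Main result]\label{thm:main}
Let $X_n$ be as in Definition \ref{def:model}. Assume {\bf A0}, and either {\bf A1} or {\bf A2}.
\begin{enumerate}
\item For every $z\in\C$, the number $\log\Delta(x-z)$ is finite and \eqref{problem} holds almost surely.
\item Almost surely, $\mu_{X_n}$ converges weakly to $\mu_x$.
\end{enumerate}
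\end{theo}

\begin{rem}
It matters that the $\sigma_s$ are permutations. Deleting a single edge from a weighted directed cycle makes its matrix nilpotent without changing the local limit.
\end{rem}

For the free group we obtain a directed form of McKay's theorem.

\begin{coro}[Oriented Kesten--McKay law]\label{cor:KM}
Let $d\ge2$. Let $G_n$ be any digraphs on $n$ vertices with all in- and out-degrees equal to $d$, whose underlying undirected multigraphs have $o(n)$ cycles of each fixed length. Give the edges i.i.d.\ weights $\xi_e$ with a regular law. Then the ESD of the weighted adjacency matrix converges almost surely to a limit that depends only on $d$ and the law of $|\xi_e|$. If $|\xi_e|=1$, the limit has density
\[
\frac{d^2(d-1)}{\pi(d^2-|z|^2)^2}\,1_{\{|z|\le\sqrt d\}} .
\]
\end{coro}

The phases may be uniform on an arbitrarily short arc. Real and complex Gaussian weights are covered by the first assertion.

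\begin{coro}[Determinant approximation under weak disorder]\label{cor:det}
Assume {\bf A2}. Let $m\in\C[\Gamma]$, let $M_n$ be the matrix by which $m$ acts on $\ell^2(\Gamma/\Gamma_n)$, and let $W_n$ be diagonal with i.i.d.\ entries uniform on the unit circle. For each $\delta>0$ the inner limit below exists almost surely and is deterministic, and
\[
\lim_{\delta\downarrow0}\ \lim_{n\to\infty}\frac1n\log|\det(M_n+\delta W_n)|=\log\Delta(m).
\]
\end{coro}

On expanders, homogeneity of the local limit is not needed.

\begin{theo}[Expanders]\label{thm:exp}
Assume {\bf A3} and let $X_n=M_n+\diag(\xi_i)$, where the $\xi_i$ are i.i.d.\ with a bounded regular law. For every $z\in\C$,
\begin{equation}\label{UI}
\lim_{t\downarrow0}\ \sup_n\ \frac1n\,\E\Big[\tfrac12\log\det\big(t^2+|X_n-z|^2\big)-\log|\det(X_n-z)|\Big]=0 .
\end{equation}
If moreover the expected normalized $*$-moments of $X_n$ converge to those of an element $x$ of a tracial von Neumann algebra, then both conclusions of Theorem \ref{thm:main} hold.
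\end{theo}

\subsection{Outline of the proof}
We absorb $-z$ into the diagonal. No lower bound on the smallest singular value is used.

\subsubsection*{1. From the determinant to a scaling (Section \ref{sec:scaling})}
We show that $\log|\det X|$ is close to the infimum of $F(u,v)$ over scalings with $u_i+v_j\le L$ at each random entry, with an error that is small when $L$ is large. The vectors $e^{2u},e^{2v}$ play the part of the solution $(r,\tilde r)$ of the regularized equations in \cite{CHNR}, and the constraint plays the part of the bound $r_i\tilde r_i\le|z|^{-2}$. This step uses the capacity method of Gurvits \cite{Gurvits}, in the form developed by Anari and Oveis Gharan \cite{AOG} and by Straszak and Vishnoi \cite{SV}. It also uses fractional moments in the spirit of Aizenman and Molchanov \cite{AM}. For other links between capacity and Fuglede--Kadison determinants see \cite{MS,Kargin}.

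\subsubsection*{2. Bounding the scaling (Section \ref{sec:bounds})}
The optimal scaling is random and may be enormous. A trace identity turns the one-sided constraint into a bound on the average of $|u_i+v_j|$ over the edges. On an expander this propagates to a bound on $u$ itself, which proves \eqref{UI}. In general it only allows us to round the scaling into a deterministic family of small entropy. Concentration then lets us treat the scaling as independent of the weights.

\subsubsection*{3. Deterministic scalings (Section \ref{sec:det})}
It remains to see that no deterministic scaling lowers $\E F$ below $n\log\Delta(x)$ at leading order. Under {\bf A2} this follows from symmetry and convexity. Under {\bf A1} we show that the scaling acts asymptotically like a real character of the group, whose effect is controlled by convexity. The principle that a subharmonic function with a translation symmetry is convex is classical. It was recently applied to Brown measures of GUE polynomials in \cite{CKMYZ}.

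\subsection{Open questions}
Continuity of the weights is used in Section \ref{sec:scaling}. Our argument therefore does not cover random signs, unweighted digraphs, or determinant approximation without disorder. It also gives no rate in Corollary \ref{cor:det}, and one would like to know how fast $\delta$ may tend to zero with $n$.

\section{From the determinant to a diagonal scaling}\label{sec:scaling}

In this section $X=M+\sum_{e\in\cR}\xi_eE_e$. Here $M$ is any deterministic matrix, and $\cR$ is a list of at most $Cn$ positions, possibly with repetitions, that contains the graph of a permutation. The $\xi_e$ are independent and satisfy \eqref{regular}. This covers the matrices $X_n-z$ of both theorems.

A scaling is \emph{$L$-admissible} if $u_i+v_j\le L$ for every position $(i,j)$ in $\cR$. Let $F_L^*$ be the infimum of $F$ over the $L$-admissible scalings.

\begin{prop}\label{prop:scaling}
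For all $L\ge1$,
\[
\E F_L^*\le\E\log|\det X|+Ce^{-\gamma L/2}n .
\]
\end{prop}

A \emph{matching} is a subset $\pi\subset\cR$ with distinct rows and distinct columns. Let $D_\pi$ be the minor of $X$ obtained by deleting those rows and columns, and let $D=D_\emptyset=\det X$.

\subsection{A deterministic inequality}
A real polynomial is \emph{stable} if it has no zero with all variables in the open upper half-plane. We use three standard facts; see \cite{Wagner} for a survey.
\begin{enumerate}
\item[(S1)] If $H$ is Hermitian, then $\det(\diag(\zeta_i)+H)$ is stable.
\item[(S2)] If $p$ is stable and multi-affine, $i\ne j$ and $t\ge0$, then $(1-t\partial_i\partial_j)p$ is stable or zero \cite{LS}.
\item[(S3)] If $p$ is stable and multi-affine, then $\partial_ip\,\partial_jp\ge p\,\partial_i\partial_jp$ at all real points \cite[Theorem 5.6]{Branden}.
\end{enumerate}

\begin{lemma}\label{lem:stable}
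With $t=e^{-L}$, for every realization of $X$,
\[
e^{2F_L^*}\le(1+t)^{|\cR|}\sum_{\pi}t^{|\pi|}|D_\pi|^2 .
\]
\end{lemma}

\begin{proof}
For $a,b\in\R^n$ put
\[
Z(a,b)=\sum_{|I|=|J|}|\det X_{I^c,J^c}|^2\prod_{i\in I}a_i\prod_{j\in J}b_j
=(-1)^n\det\begin{pmatrix}\diag(a)&X\\X^*&-\diag(b)\end{pmatrix}.
\]
List the positions of $\cR$ as $(i_1,j_1),\dots,(i_m,j_m)$. Define $Z_0=Z$ and $Z_k=(1+t\,\partial_{a_{i_k}}\partial_{b_{j_k}})Z_{k-1}$. Each $Z_k$ is nonzero and multi-affine with nonnegative coefficients. By (S1) and (S2) it is stable in the variables $(a,-b)$.

Fix $k$ and write $Q=Z_{k-1}$. Let $Q_a,Q_b,Q_{ab}$ be its derivatives in $a_{i_k}$ and $b_{j_k}$, evaluated at a point $(a,b)$ with nonnegative coordinates. Because of the sign change in $b$, (S3) gives $Q_aQ_b\le QQ_{ab}$. With $\mathbf e_i$ the coordinate vectors, it follows that
\begin{align*}
\inf_{\rho>0}Q\big(a+t\rho\,\mathbf e_{i_k},\,b+t\rho^{-1}\mathbf e_{j_k}\big)
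&=Q+2t\sqrt{Q_aQ_b}+t^2Q_{ab}\\
&\le Q+t(Q+Q_{ab})+t^2Q_{ab}=(1+t)Z_k(a,b).
\end{align*}
Applying this for $k=1,\dots,m$ in turn, we get
\[
\inf_{\rho_1,\dots,\rho_m>0}Z\Big(t\sum_k\rho_k\mathbf e_{i_k},\ t\sum_k\rho_k^{-1}\mathbf e_{j_k}\Big)
\le(1+t)^mZ_m(0,0)=(1+t)^m\sum_\pi t^{|\pi|}|D_\pi|^2 .
\]
The vectors $a,b$ on the left have positive coordinates and satisfy $a_{i_k}b_{j_k}\ge t^2$ for all $k$. Thus $u_i=-\frac12\log a_i$ and $v_j=-\frac12\log b_j$ define an $L$-admissible scaling, and $Z(a,b)=e^{2F(u,v)}$.
\end{proof}

\subsection{Fractional moments}

\begin{lemma}\label{lem:frac}
Almost surely $D\neq0$, and $\E|D_\pi/D|^\gamma\le C_0^{|\pi|}$ for every matching $\pi$. In particular, $\E|D|^{-\gamma}\le C_0^n$.
\end{lemma}

\begin{proof}
Let $\pi=\{e_1,\dots,e_k\}$ and $\pi_l=\{e_1,\dots,e_l\}$. As a polynomial in the weights, $D_{\pi_l}$ equals $\pm\partial D_{\pi_{l-1}}/\partial\xi_{e_l}$. We may assume that $D_\pi$ is not the zero polynomial. Then no $D_{\pi_l}$ is, and since regular laws have no atoms, all these minors are almost surely nonzero. We can write
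\[
D_{\pi_{l-1}}=\pm D_{\pi_l}(\xi_{e_l}-\zeta_l),
\]
where $\zeta_l$ does not depend on $\xi_{e_1},\dots,\xi_{e_l}$. Hence $|D_\pi/D|^\gamma=\prod_l|\xi_{e_l}-\zeta_l|^{-\gamma}$. Integrate $\xi_{e_1},\xi_{e_2},\dots$ in this order and use \eqref{regular}. For the assertions on $D$, take for $\pi$ the graph of a permutation, so that $D_\pi=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:scaling}]
The function $r\mapsto r^{\gamma/2}$ is subadditive. By Lemma \ref{lem:frac},
\[
\E\Big(\sum_\pi t^{|\pi|}|D_\pi/D|^2\Big)^{\gamma/2}\le\sum_\pi(C_0t^{\gamma/2})^{|\pi|}\le(1+C_0t^{\gamma/2})^{|\cR|}.
\]
Jensen's inequality and Lemma \ref{lem:stable} now give
\[
\E\big(F_L^*-\log|D|\big)\le\big(\tfrac t2+\gamma^{-1}C_0t^{\gamma/2}\big)|\cR| .\qedhere
\]
\end{proof}

\subsection{Concentration}
The constants in the next lemma do not depend on the scaling.

\begin{lemma}\label{lem:conc}
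There is $\theta_0>0$ such that, if $G=\log|\det X|$ or $G=F(u,v)$ for a deterministic scaling, then
\[
\E e^{\theta(G-\E G)}\le e^{C\theta^2n}\qquad(|\theta|\le\theta_0).
\]
\end{lemma}

\begin{proof}
Single out one weight $\xi$. By \eqref{F}, $e^G=\|A+\xi B\|$ for two vectors $A,B$ that depend only on the other weights. Put $N=\|A\|+\|B\|$, which is almost surely positive. By projecting on $B$ we find $\zeta$, independent of $\xi$, with $\|A+\xi B\|\ge\|B\|\,|\xi-\zeta|$. Also $\|A\|\le\|A+\xi B\|+|\xi|\,\|B\|$. Therefore
\[
\frac{e^G}N\le1+|\xi|,\qquad \frac N{e^G}\le1+\frac{1+|\xi|}{|\xi-\zeta|}.
\]
By \eqref{regular} and the Cauchy--Schwarz inequality, $W=G-\log N$ satisfies $\E_\xi\,e^{\gamma|W|/2}\le C$, uniformly in the other weights.

Now reveal the weights one by one, generating a filtration $(\cF_k)$, and let $\xi$ be the $k$th. Since $N$ does not depend on $\xi$, the $k$th increment of the martingale $\E[G|\cF_k]$ is $d_k=\E[W|\cF_k]-\E[W|\cF_{k-1}]$. Jensen's inequality gives $\E[e^{\gamma|d_k|/2}|\cF_{k-1}]\le C$. As $d_k$ is centered, $\E[e^{\theta d_k}|\cF_{k-1}]\le e^{C\theta^2}$ for $|\theta|\le\gamma/4$. There are at most $Cn$ increments.
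\end{proof}

\section{Bounding the scalings via the trace identity}\label{sec:bounds}

\subsection{Some preparation}

\begin{lemma}\label{lem:ell}
Let $Y$ be a square matrix.
\begin{enumerate}
\item Adding $\delta$ to one entry of $Y$ changes $\ell(Y)$ by at most $\log(1+|\delta|)$.
\item If each row and column of $Y$ has at most $k$ nonzero entries, then $\sum_{i,j}\log^+|Y_{ij}|\le2k^2\ell(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{ell}, $e^{\ell(Y)}$ is the norm of the vector of all minors of $Y$. The change in (1) adds to this vector $\delta$ times a vector whose nonzero coordinates are, up to sign, distinct minors of $Y$. So the norm grows by a factor at most $1+|\delta|$. The reverse bound follows by symmetry.

For (2), say that two nonzero entries $(i,j)$ and $(i',j')$ conflict if $Y_{ij'}\ne0$ or $Y_{i'j}\ne0$. Each entry conflicts with fewer than $2k^2$ others, so the entries can be split into $2k^2$ classes without conflicts. In each class, the entries of modulus above $1$ form a diagonal submatrix up to reordering. Their product is thus a minor up to sign, and has modulus at most $e^{\ell(Y)}$.
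\end{proof}

\subsection{Expanders}

\begin{proof}[Proof of \eqref{UI}]
Write $X=X_n-z$ and let $\cR$ be the diagonal. Fix $L\ge1$ and $K\ge\max(L,2)$. By Lemma \ref{lem:ell}(1), $F(0,0)\le Cn$. Take any $L$-admissible scaling with $F(u,v)\le F(0,0)$.

Increasing $v$ decreases $F$, so we may assume that $u_i+v_i=L$ for all $i$. After adding a constant to $u$ and subtracting it from $v$, we may also assume that $0$ is a median of $u$. The matrix $Y=e^uXe^v$ has entries $X_{ij}e^{L+u_i-u_j}$ and satisfies $\ell(Y)=F(u,v)+Ln\le CLn$. Let $\mathcal E$ be the set of pairs $i\ne j$ with $|X_{ij}|\ge\sigma_0$. Lemma \ref{lem:ell}(2) and {\bf A3}, applied to the level sets of $u$, give
\[
CLn\ge\sum_{(i,j)\in\mathcal E}(u_i-u_j)^+=\int_\R\big|\{(i,j)\in\mathcal E:u_i>h\ge u_j\}\big|\,dh\ge\kappa\sum_i|u_i| .
\]
Thus $\int_K^{K^2}|\{i:|u_i|>R\}|\,dR\le CLn$. We can therefore choose $R\in[K,K^2]$ so that $I=\{i:|u_i|>R\}$ satisfies $R|I|\le CLn/\log K$.

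Put $c=L+2R\le3R$ and $X'=X_{I^c,I^c}$. On $I^c$ we have $u\le R$ and $v\le L+R$. Monotonicity of the function \eqref{F} attached to $X'$ gives
\[
\ell(Y)\ge\ell(Y_{I^c,I^c})\ge\ell(e^cX')-(c-L)|I^c| .
\]
By Lemma \ref{lem:ell}(1), $\ell(e^cX')\ge\ell(e^cX)-Cc|I|$. Hence $F(u,v)\ge\ell(e^cX)-cn-Cc|I|$. Since $c\le3K^2$, we conclude that
\[
F_L^*\ge\tfrac12\log\det\big(e^{-6K^2}+X^*X\big)-\frac{CLn}{\log K}.
\]
Combine this with Proposition \ref{prop:scaling}, and let $K\to\infty$ and then $L\to\infty$.
\end{proof}

\subsection{Schreier matrices}\label{sec:schreier}
For the rest of this section and in the next one, we work under the assumptions of Theorem \ref{thm:main}. We absorb $-z$ into $\nu_1$, write $X$ and $x$ for the shifted objects, and discard the labels with $\nu_s=\delta_0$. The list $\cR$ consists of the edges whose label has a regular law. We call these edges random and the others deterministic.

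For a scaling and an edge $e$ with row $i$ and column $j$, put $y_e=u_i+v_j$. Since each $\sigma_s$ is a permutation, we have the \emph{trace identity}
\begin{equation}\label{trace}
\sum_{i\in[n]}y_{(i,s)}=T\qquad\text{for every label }s .
\end{equation}
In particular, $F(u,v)$ depends on the scaling only through $y$. Let $\Xi=\sum_e\log(1+|\xi_e|)$. Then $F(0,0)=\ell(X)\le\Xi$ by Lemma \ref{lem:ell}(1). Also $\E e^{\gamma\Xi}\le e^{Cn}$, so there is a constant $C_1$ with
\begin{equation}\label{Xi}
\PP(\Xi>C_1n)\le e^{-n}.
\end{equation}

\begin{lemma}\label{lem:apriori}
There is a constant $C_2$ such that the following holds for $n$ large and $L\ge1$. If $\Xi\le C_1n$, then every $L$-admissible scaling with $F(u,v)\le F(0,0)$ satisfies $\sum_e|y_e|\le C_2Ln$.
\end{lemma}

\begin{proof}
Let $Y=e^uXe^v$. Since $\ell(Y)\ge0$, we have $T\ge-F(u,v)\ge-C_1n$. By \eqref{trace} for a random label, $T\le Ln$. Therefore $\ell(Y)=F(u,v)+T\le CLn$.

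Let $Y^{\mathrm d}$ be the part of $Y$ carried by the deterministic edges. By Lemma \ref{lem:ell}(1) and admissibility,
\[
\ell(Y^{\mathrm d})\le\ell(Y)+\sum_{e\in\cR}\log(1+e^L|\xi_e|)\le CLn .
\]
Distinct deterministic edges occupy distinct positions. This is clear under {\bf A1}, and holds for large $n$ under {\bf A2}. Their weights are fixed nonzero numbers, so Lemma \ref{lem:ell}(2) bounds the sum of $y_e^+$ over these edges by $CLn$. On the random edges $y_e^+\le L$. Finally, by \eqref{trace}, the sum $\sum_e|y_e|$ equals $2\sum_ey_e^+$ minus $T$ times the number of labels.
\end{proof}

Fix $K\ge L$ and put $\eta=C_2L/K$. Let $\cN$ be the set of $2K$-admissible scalings such that
\[
y_e\in K\Z\ \text{ for all }e,\qquad\sum_e|y_e/K-1|\le\eta n,
\]
where two scalings with the same $y$ are identified. This set is deterministic, and it contains the scaling with $y\equiv K$. For $\eta\le1/2$, the number of vectors in $\Z^m$ of $\ell^1$ norm at most $\eta n$ is at most $\eta^{-\eta n}\big(\frac{1+\eta}{1-\eta}\big)^m$. Hence
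\begin{equation}\label{entropy}
\log|\cN|\le C\eta^{1/2}n .
\end{equation}

\begin{lemma}\label{lem:round}
If $n$ is large and $\Xi\le C_1n$, then $F_L^*\ge\min_{\cN}F$.
\end{lemma}

\begin{proof}
Take a scaling as in Lemma \ref{lem:apriori}. For $h\in[0,K)$ define
\[
u_i'=h+K\Big\lceil\frac{u_i-h}K\Big\rceil,\qquad v_j'=K-h-K\Big\lceil\frac{-v_j-h}K\Big\rceil .
\]
Then $u'\ge u$ and $v'\ge v$, so $F(u',v')\le F(u,v)$. For an edge with row $i$ and column $j$,
\[
\frac{y_e'}K-1=\Big\lceil\frac{u_i-h}K\Big\rceil-\Big\lceil\frac{-v_j-h}K\Big\rceil .
\]
This integer is at most $1$ when $y_e\le K$, and the average of its absolute value over $h$ is $|y_e|/K$. So $(u',v')\in\cN$ for some $h$.
\end{proof}

\begin{prop}\label{prop:decouple}
If $L\ge1$ is fixed and $K$ is fixed and large enough in terms of $L$, then as $n\to\infty$,
\[
\E\log|\det X|\ge\min_{\cN}\E F-C\big(e^{-\gamma L/2}+\eta^{1/4}\big)n-o(n).
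\]
\end{prop}

\begin{proof}
We always have $F_L^*\ge\log|\det X|$ and $\min_\cN F\le F(0,0)\le\Xi$. By Lemma \ref{lem:frac} and the exponential moment of $\Xi$, both $\log^-|\det X|$ and $\Xi$ have second moment $O(n^2)$. Lemma \ref{lem:round} and \eqref{Xi} therefore give $\E F_L^*\ge\E\min_\cN F-o(n)$.

Next, Lemma \ref{lem:conc} with $\theta=\eta^{1/4}\le\theta_0$ and \eqref{entropy} give
\[
\E\max_\cN(\E F-F)\le\frac1\theta\log\sum_{\cN}\E e^{\theta(\E F-F)}\le\frac{\log|\cN|}\theta+C\theta n\le C\eta^{1/4}n .
\]
We conclude with Proposition \ref{prop:scaling}.
\end{proof}

\section{Asymptotics along deterministic scalings}\label{sec:det}

We keep the conventions of Section \ref{sec:schreier}. For $t>0$ put
\[
\cU_n(t)=\frac1{2n}\E\log\det(t^2+X^*X),\qquad\cU(t)=\tfrac12\tau\log(t^2+x^*x).
\]
For $w=(w_s)$ with complex coordinates, let $X[w]$ and $x[w]$ be obtained by multiplying the weights of label $s$ by $e^{w_s}$. When the weights are bounded, put $\Lambda(w)=\frac12\tau\log(1+x[w]^*x[w])$. The following routine consequences of local convergence are proved in the appendix.

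\begin{lemma}\label{lem:local}
Statements \textup{(1)} and \textup{(2)} hold for bounded weights, regular or not.
\begin{enumerate}
\item We have $n^{-1}\E\,\ell(X[w])\to\Lambda(w)$, locally uniformly in $w$.
\item Let $c\in\R$, let $B$ be a deterministic set of $o(n)$ edges, and let $W=e^c\sum_{e\notin B}\xi_eE_e$. For $e\notin B$ with row $i$ and column $j$, set
\[
p_e=\E\Real\Big(e^c\xi_e\big[(1+W^*W)^{-1}W^*\big]_{ji}\Big).
\]
Let $\bar p_s$ be the derivative of $\Lambda$ at $c\one$ in the real direction $w_s$. Then the $p_e$ are uniformly bounded, and $\sum_{(i,s)\notin B}|p_{(i,s)}-\bar p_s|=o(n)$.
\item Under {\bf A0}, $\cU_n(t)\to\cU(t)$. Moreover, if each weight is replaced by $\xi_e1_{\{|\xi_e|\le R\}}$, the corresponding value of $\cU(t)$ converges to the original one as $R\to\infty$.
\end{enumerate}
\end{lemma}

\begin{prop}\label{prop:ident}
Fix $K'<\infty$. For each $n$, let $(u,v)$ be a deterministic $K'$-admissible scaling with $\sum_e|y_e|\le K'n$. Then
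\[
\liminf_{n\to\infty}\frac1n\E F(u,v)\ge\log\Delta(x).
\]
\end{prop}

\subsection{Proof under A2}
Right translations of $\Gamma/\Gamma_n$, acting simultaneously on rows and columns, preserve the law of $X$. They therefore preserve the convex function $\E F$. Averaging over them replaces $u$ and $v$ by constant vectors whose values add up to $T/n\le K'$. So $n^{-1}\E F(u,v)\ge\cU_n(e^{-K'})$, which tends to $\cU(e^{-K'})\ge\log\Delta(x)$. \qed

\subsection{Proof under A1}
We pass to subsequences freely, starting with one along which the lower limit is attained and $T/n\to c$. We will show that the lower limit is at least $\cU(e^{-c})$, which suffices.

Truncating the random weights at level $R$ changes $n^{-1}\E F(u,v)$ by at most
\[
\sum_s\E\big[\log(1+e^{K'}|\xi_{(1,s)}|);\,|\xi_{(1,s)}|>R\big],
\]
by Lemma \ref{lem:ell}(1). This tends to zero as $R\to\infty$. In view of Lemma \ref{lem:local}(3), we may assume that the weights are bounded. Regularity will not be used again.

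\subsubsection*{Step 1: Exceptional edges}
The empirical laws of $(|y_e|)_e$ have bounded means. Along a subsequence they converge weakly to a law with finite mean. Choose $R_n\to\infty$ so slowly that the empirical means of $|y_e|1_{\{|y_e|\le R_n\}}$ converge to that mean. Let $B=\{e:|y_e|>R_n\}$. Then $|B|=o(n)$, and the family $(y_e1_{\{e\notin B\}})$ is uniformly integrable for the normalized counting measures. Along a further subsequence, the limits
\[
\chi_s=\lim\frac1n\sum_{i:\,(i,s)\notin B}y_{(i,s)},\qquad\beta=\lim\frac1n\sum_{e\in B}y_e^+
\]
exist. The trace identity \eqref{trace} gives
\begin{equation}\label{chi}
\chi_s-c\ge-\beta\qquad\text{for every label }s .
\end{equation}

\subsubsection*{Step 2: Removing the exceptional edges}
Let $Y=e^uXe^v$, and let $Y'$ be the same matrix with the edges of $B$ removed. We claim that
\begin{equation}\label{gain}
\ell(Y)\ge\ell(Y')+\beta n-o(n).
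\end{equation}
By admissibility and {\bf A1}, for large $n$ every edge of $B$ with $y_e>0$ is a deterministic diagonal edge $(i,1)$. Let $I$ be the set of these indices $i$.

Delete from $Y$ the edges of $B$ with $y_e<0$. Delete also the edges with label $s\ne1$ whose row or column lies in $I$. We have deleted $o(n)$ edges, each contributing a bounded amount to an entry of $Y$, so $\ell$ changes by $o(n)$. What remains is the direct sum of a diagonal matrix on $I$ and a matrix $Y''$ on $I^c$. The diagonal block has entries $\xi_{(i,1)}e^{y_{(i,1)}}$, where $\xi_{(i,1)}$ is a fixed nonzero number, so it contributes at least $\beta n-o(n)$ to $\ell$. Finally, $Y'$ differs from $0\oplus Y''$ by $o(n)$ bounded entries. This proves \eqref{gain}.

\subsubsection*{Step 3: A tangent line}
For $r\in\R$ define
\[
\psi(r)=\E\,\ell\Big(\sum_{e\notin B}e^{c+r(y_e-c)}\xi_eE_e\Big).
\]
The exponent is a function of the row plus a function of the column. So \eqref{ell} is the logarithm of a sum of exponentials in $r$, and $\psi$ is convex. We have $\psi(1)=\E\,\ell(Y')$. By Lemmas \ref{lem:ell}(1) and \ref{lem:local}(1), $\psi(0)=n\Lambda(c\one)+o(n)$. Differentiation gives $\psi'(0)=\sum_{e\notin B}p_e(y_e-c)$. Lemma \ref{lem:local}(2) and uniform integrability then yield
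\begin{equation}\label{tangent}
\liminf\frac1n\E\,\ell(Y')\ge\Lambda(c\one)+\sum_s\bar p_s(\chi_s-c).
\end{equation}

\subsubsection*{Step 4: The vector $\chi$ respects the relations of $\Gamma$}
Let $s_1,s_1',\dots,s_k,s_k'$ be labels with $(s_k')^{-1}s_k\cdots(s_1')^{-1}s_1=1$. We claim that
\begin{equation}\label{closed}
\sum_{l=1}^k(\chi_{s_l}-\chi_{s_l'})=0 .
\end{equation}
Start from a row $i$ and follow the edge of label $s_1$ to a column. From there follow the edge of label $s_1'$ backwards to a row, and continue in this way. For all but $o(n)$ starting points, the walk avoids $B$ and returns to row $i$. The alternating sum of the $y_e$ along such a walk telescopes to zero. At each step, the edge used is a bijective function of $i$ among the edges of its label. Averaging over $i$ and using uniform integrability proves \eqref{closed}.

\subsubsection*{Step 5: The sign of the linear term}
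For $\zeta\in\C$ put $h(\zeta)=\Lambda\big(c\one+\zeta(\chi-c\one)\big)$. By \eqref{ell}, $\ell(X[w])$ is the logarithm of the norm of a holomorphic vector function of $w$. Lemma \ref{lem:local}(1) thus shows that $h$ is subharmonic.

Each moment $\tau\big((x[w]x[w]^*)^k\big)$ is a sum over sequences of labels as in Step 4, in which $w$ enters through the factor $\exp\sum_l(w_{s_l}+\overline{w_{s_l'}})$. By \eqref{closed}, for $w=c\one+\zeta(\chi-c\one)$ this factor does not depend on $\Imm\zeta$. Hence $h$ depends only on $\Real\zeta$, and it is convex on $\R$.

For $r<0$, \eqref{chi} shows that all the multipliers $e^{w_s}$ are at most $e^{c+\beta|r|}$. So $h(r)\le\beta|r|+O(1)$ as $r\to-\infty$. Since $h(r)\ge h(0)+rh'(0)$, this forces
\[
\sum_s\bar p_s(\chi_s-c)=h'(0)\ge-\beta .
\]
Together with \eqref{gain} and \eqref{tangent}, we obtain
\[
\liminf\frac1n\E F(u,v)=\liminf\frac1n\big(\E\,\ell(Y)-T\big)\ge\Lambda(c\one)-c=\cU(e^{-c}). \qed
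\]

\section{Conclusion of the proofs}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:exp}}
Fix $z$. In the setting of Theorem \ref{thm:main}, Lemma \ref{lem:local}(3) gives
\[
\limsup_n\frac1n\E\log|\det(X_n-z)|\le\inf_{t>0}\cU(t)=\log\Delta(x-z).
\]
By Lemma \ref{lem:frac} the left side is finite, and hence so is the right side.

For fixed $L$ and $K$, Proposition \ref{prop:ident} applies to a minimizer of $\E F$ over $\cN$. Proposition \ref{prop:decouple} then gives
\[
\liminf_n\frac1n\E\log|\det(X_n-z)|\ge\log\Delta(x-z)-Ce^{-\gamma L/2}-C(L/K)^{1/4}.
\]
Letting $K\to\infty$ and then $L\to\infty$ proves \eqref{problem} in expectation. In the setting of Theorem \ref{thm:exp}, the same conclusion follows from \eqref{UI}, because the matrices are uniformly bounded and their $*$-moments converge. In both settings, Lemma \ref{lem:conc} and the Borel--Cantelli lemma give almost sure convergence.

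It remains to pass to the ESD. Put $U_n(z)=n^{-1}\log|\det(X_n-z)|$. By Fubini's theorem, almost surely $U_n(z)\to\log\Delta(x-z)$ for almost every $z$. By Lemma \ref{lem:ell}(1),
\[
U_n(z)\le n^{-1}\ell(X_n)+\log(1+|z|),
\]
and $n^{-1}\ell(X_n)$ is almost surely bounded, by \eqref{Xi} or by boundedness of the entries.

A sequence of subharmonic functions that is locally bounded above either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\mathrm{loc}}$ \cite[Theorem 4.1.9]{Hormander}. Applying this to every subsequence, we see that $U_n\to\log\Delta(x-\cdot)$ in $L^1_{\mathrm{loc}}$. Taking Laplacians, $\mu_{X_n}\to\mu_x$ vaguely. The convergence is weak because $\mu_x$ is a probability measure. \qed

\subsection{Proof of Corollary \ref{cor:KM}}
By K\"onig's theorem, the edges of $G_n$ split into the graphs of $d$ permutations. These define an action of the free group on $d$ generators. If a nontrivial reduced word fixes a vertex, that vertex is within bounded distance of a cycle of bounded length. So the action is a sofic approximation, and Theorem \ref{thm:main} applies under {\bf A1} with $\nu_1=\delta_0$.

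The Cayley graph is a tree. Conjugation by a diagonal unitary operator therefore replaces all the weights of $x$ by their moduli, without changing the spectral measure of $|x-z|$ at the root. If the moduli equal $1$, we obtain the sum of $d$ free Haar unitaries, whose Brown measure has the stated density \cite{HL}. \qed

\subsection{Proof of Corollary \ref{cor:det}}
By Theorem \ref{thm:main} under {\bf A2}, the inner limit equals $\log\Delta(m+\delta\omega)$, where $\omega$ is the diagonal operator with i.i.d.\ uniform phases. The function $\zeta\mapsto\log\Delta(m+\zeta\omega)$ is subharmonic or identically $-\infty$ \cite{Brown}. It is radial, because the law of $\omega$ is rotation invariant. By the sub-mean inequality and upper semicontinuity, it tends to its value at $0$ as $\zeta\to0$. \qed

\appendix
\section{Remaining proofs}

\subsection{Proof of Lemma \ref{lem:local}}
Fix a radius. For all but $o(n)$ points $i$, the map $g\mapsto\sigma_g(i)$ identifies the labeled ball of that radius around $1$ in the Cayley graph with the ball around $i$, and the latter contains no edge of $B$. At such points, the expectation of any local polynomial expression in the weights agrees with its counterpart on $\Gamma$.

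When the weights are bounded and $w$ stays in a compact set, all the operators involved are uniformly bounded. Uniform polynomial approximation of $\log(1+r)$ gives (1). The same argument applied to $(1+r)^{-1}$ gives (2), once we note that
\[
\bar p_s=\Real\tau\big((1+a^*a)^{-1}a^*a_s\big),
\]
where $a=e^cx$ and $a_s$ is the part of $a$ with label $s$.

For (3), Lemma \ref{lem:ell}(1) shows that truncation at level $R$ changes $\cU_n(t)$ by an amount that tends to zero as $R\to\infty$, uniformly in $n$. Let $x^R$ be the truncated operator and let $\xi_s$ have law $\nu_s$. The support of $x-x^R$ has trace at most $\sum_s\PP(|\xi_s|>R)$, so the spectral distribution functions of $|x|$ and $|x^R|$ differ by at most this amount. Both distributions give mass at most $\sum_s\PP(|\xi_s|>r/|S|)=O(r^{-\gamma})$ to $(r,\infty)$. Hence the truncated value of $\cU(t)$ converges to $\cU(t)$. Now apply (1) to the truncated weights. \qed

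\end{document}
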